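# Approximate Envy-Freeness with Nearly Quadratic Queries via Local Comparison

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to polylogarithmic factors, how many Robertson–Webb queries are needed to divide a whole cake among $n$ agents so that no agent envies another by more than $\varepsilon$. The upper bounds known to us either grow linearly in $1/\varepsilon$ or are at least cubic in $n$. We give a deterministic protocol that uses $O(n^2\log^{17}(n/\varepsilon))$ queries for arbitrary additive valuations. It follows that the query complexity is $n\cdot\min\{n,1/\varepsilon\}$ up to factors polylogarithmic in $n/\varepsilon$.

The protocol starts from a one-cutter procedure in which the agents pick pieces in order. It then removes the remaining envy by local repairs, in which one set of agents revises its claims while everyone else stands still.

## 1 Introduction

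An envy-free division of a cake must satisfy $n(n-1)$ comparisons, and Procaccia [18] showed that finding one takes $\Omega(n^2)$ queries. Polynomial protocols have recently been found [4, 16], but their exponents are far from two. A gap remains even if we tolerate an error $\varepsilon$ in each comparison. At $\varepsilon=n^{-2}$, the methods known to us use on the order of $n^3$ queries or more.

**Problem 1.** How many queries are needed to find a complete $\varepsilon$-envy-free allocation? Do about $n^2$ queries suffice when $\varepsilon$ is an arbitrary inverse polynomial in $n$?

A related question appears in the work of Abebe, Kleinberg and Parkes [1], in which agents compare themselves only with their neighbors in a network. Their protocol has one apex agent cut equal pieces, lets the others choose in order, and leaves the remainder to the apex. With $O(n^2)$ queries it removes envy along every edge of the cone of a directed acyclic graph. They also show that choosing from a fixed menu of pieces can do no more: a cycle of comparisons that avoids the cutter defeats it. Our protocol refines its menu, but only where envy remains.

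**Problem 2.** Can the remaining envy be removed by local revisions, with only polylogarithmically many refinements of each agent's menu?

**Overview of Results.** We answer both problems.

**Theorem 1.1.** *For every $n\ge2$ and $0<\varepsilon\le1$, a deterministic protocol finds a complete $\varepsilon$-envy-free allocation with $O(n^2\log^{17}(n/\varepsilon))$ queries.*

**Theorem 1.2.** *For $n\ge4$ and $\varepsilon\le1/8$, the query complexity of complete $\varepsilon$-envy-free division is $n\cdot\min\{n,1/\varepsilon\}$, up to factors polylogarithmic in $n/\varepsilon$.*

The new content of Theorem 1.2 is the upper bound for $\varepsilon<1/n$. The same bound holds for multiplicative envy. If we run the protocol with error $\varepsilon/(2n)$, every agent receives at least $1/(2n)$, so she values no other share above $1+\varepsilon$ times her own. Our allocations are not exactly envy-free, and we have not optimized the exponent of the logarithm.

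Our first step resembles the protocol of [1]. We run this step with a fictitious apex whose valuation is the sum of all valuations, and use its one-directional guarantee to show that each layer of our protocol allocates a constant fraction of the remaining cake. For Problem 2, we let agents bid on pieces by trimming them. We show that an auction on a coarse menu of bids nearly reproduces the number of pieces each agent would win on the full menu, after a few bisections of the menu.

Section 2 sets up the bids. Section 3 solves the local problem for one set of agents. Section 4 combines local solutions and proves Theorem 1.1. Section 5 proves Theorem 1.2.

### 1.1 Background on Envy-Free Cake Cutting

Brams and Taylor [7] gave a finite protocol for exact envy-freeness, and Aziz and Mackenzie [5] gave a bounded one. In 2026, Ye and Bai [24] reduced the bound to $n^{O(1)}2^n$. Mackenzie and Suzuki [16] then obtained $\tilde O(n^{30})$ expected queries, and Aziz [4] obtained $O(n^7\log n)$ deterministically. See also Farhadi and Hajiaghayi [11], who treat chores and mixed resources as well.

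For approximate envy-freeness, $O(n/\varepsilon)$ queries suffice, even with connected pieces; see Brânzei and Nisan [8]. A logarithmic dependence on $1/\varepsilon$ can be obtained from approximate consensus splitting, as in Alon and Graur [3]. That route creates about $n^2\log(1/\varepsilon)$ intervals, and having every agent evaluate them costs a cubic number of queries. The connected problem with few agents is studied in [13, 17]. Division on networks was developed further in [6, 23].

Several of our ingredients are known. Trimming pieces when there are more pieces than agents comes from Segal-Halevi, Hassidim and Aumann [21] and from [5]. Our auction is deferred acceptance [12] with price levels, as in Crawford and Knoer [10]. Run directly, it needs a number of steps proportional to the number of levels; Alaei, Jain and Malekian [2] discuss related difficulties with ascending auctions. Lemma 3.2 is an approximate form of the rural hospitals theorem [20]. Charging each refinement to a fixed unknown solution is in the spirit of Clarkson [9], and using spare capacity to keep repairs short is familiar from matching algorithms [14, 15].

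## 2 Relating Bids and Envy

Agent $i$ has a non-atomic probability measure $V_i$ on $[0,1]$. In the Robertson–Webb model [19], an eval query asks for $V_i(x,y)$, and a cut query asks for the leftmost $y$ with $V_i(x,y)=\alpha$.

**Definition 1 ($\varepsilon$-envy-free).** An *allocation* is a partition of $[0,1]$ into finite unions of intervals $A_1,\dots,A_n$. It is *$\varepsilon$-envy-free* if $V_i(A_i)\ge V_i(A_j)-\varepsilon$ for all $i,j$.

An *ordered piece* is a finite sequence of disjoint intervals, read one after another. Once an agent has evaluated these intervals, one cut query finds the shortest prefix of any given value to her.

We fix the following parameters, which depend on an integer $L$:

$$\Gamma=\lceil144\ln(2n/\varepsilon)\rceil,\qquad \eta=15L^2,\qquad s=32L\eta,$$

$$K=2Ls=960L^4,\qquad m=6Kn,\qquad \sigma=\frac{\varepsilon}{K\Gamma}.$$

We take $L$ to be the least positive integer with

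$$2^L\ge(\lceil1/\sigma\rceil+1)m+K. \tag{1}$$

Then $L=O(\log(n/\varepsilon))$ and $2^L>Kn$.

Until Section 4.2, we are given $m$ disjoint ordered pieces, called *columns*. Each agent has the *levels* $\sigma,2\sigma,\dots,\lceil1/\sigma\rceil\sigma$, together with at most one extra level in $(0,1]$.

**Definition 2 (Bid).** The *bid* of agent $i$ on column $t$ at level $\lambda$ is the shortest prefix of $t$ worth $\lambda$ to her. It is *void* if the column is worth less than $\lambda$. Of two bids on a column, the shorter is *stronger*. Ties are broken by agent index, and void bids are the weakest.

Each agent has a list of bids. She goes through her levels from highest to lowest, and at each level through the columns in order. After these bids, her list continues forever with bids on fresh *dummy* columns, on which nobody else bids. An agent is at *position* $x$ if she has made the first $x$ bids on her list. Advancing can only strengthen her bid on each column, and her strongest bids at a given position can be learned with at most $m$ queries.

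A *profile* $P$ specifies one bid, possibly void, for each agent and column. A vector of positions gives the profile of the strongest bids made. A column with a non-void bid is *held* by its strongest bidder, whose bid is its *winning prefix*. A column with no such bid is *unclaimed*. Let $w_i(P)$ be the number of columns that $i$ holds, dummies included, and write $w_S=\sum_{i\in S}w_i$.

We will sometimes *discard* a held column, which removes it permanently and voids all bids on it. This lowers its holder's count by one and changes no other count.

The first lemma limits the number of columns that can cross a cut in the set of agents.

**Lemma 2.1.** *Let $S$ and $I$ be disjoint sets of agents. Suppose that every agent in $S$ bids at least as strongly in $P$ as in $P'$, and every agent outside $S\cup I$ bids at most as strongly in $P$ as in $P'$. Then $w_S(P')\le w_{S\cup I}(P)$.*

*Proof.* Suppose $i\in S$ holds a column in $P'$. In $P$, her bid on it still beats the bid of every agent outside $S\cup I$. So its holder in $P$ lies in $S\cup I$. ∎

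The second lemma shows that any vector of positions already controls envy. What remains is to make every agent hold enough columns.

**Lemma 2.2.** *Fix a vector of positions. Let $\lambda_i$ be the level of agent $i$'s next bid, with $\lambda_i=0$ if that bid is on a dummy. Then $i$ values the winning prefix of each real column she holds at no less than $\lambda_i$. She values every winning prefix and every unclaimed column at no more than $\lambda_i+\sigma$.*

*Proof.* All the real bids she has made have level at least $\lambda_i$, which gives the first claim. The second is trivial if $\lambda_i$ is her highest level, since then $\lambda_i\ge1$. Otherwise let $\lambda\le\lambda_i+\sigma$ be her next higher level. She has bid on every column at level $\lambda$. So each column is either worth less than $\lambda$ to her, or has a winning prefix no longer than her bid at that level. ∎

## 3 Local Balancing

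In this section only a set $A$ of *active* agents may change their bids. We write $\|\cdot\|$ for the $\ell_1$ norm over the coordinates in $A$.

**Theorem 3.1.** *Let $1\le k\le K$, and let $u$ be a vector of positions with $w_i(u)\le k$ for all $i\in A$. With $O(K^2L^2nm)$ queries we can find $u'\ge u$, equal to $u$ outside $A$, such that*

$$\sum_{i\in A}|w_i(u')-k|\le\eta|A|.$$

Throughout the proof we measure the positions of active agents from $u$, so that they start at $0$. Each active agent keeps a window of positions. We first show how to learn which half of its window a certain solution lies in, for almost all agents at once. We then show that the few mistakes do not compound as the windows shrink.

### 3.1 Auctions on Coarse Grids

Suppose each $i\in A$ has a *window* $[l_i,r_i]\subseteq[0,2^L]$ with integer endpoints and integer midpoint $c_i$. Her *quota* at position $x$ is the non-increasing function

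$$d_i(x)=\begin{cases}2k&\text{if }x<l_i,\\ k&\text{if }l_i\le x<c_i,\\ k-1&\text{if }c_i\le x<r_i,\\ 0&\text{if }x\ge r_i.\end{cases}$$

The outer values push her toward the window. The drop at $c_i$ makes her number of columns reveal which half she is in.

A *grid* for $i$ is a set of integers in $[0,r_i]$ that contains $0,l_i,c_i,r_i$. Two consecutive grid points $a<b$ form a *cell*, and $d_i$ is constant on $[a,b)$. An agent crosses a cell in *steps*. Each step replaces one of her bids at position $a$ by the corresponding, different bid at position $b$. If the two positions give the same bids, she crosses in one step.

When she has started but not finished crossing, we say that she *straddles* the cell, and we write $a_i,b_i$ for its ends. Otherwise $a_i=b_i$ is the grid point where she stands. A cell of length one is never straddled.

The *auction* on the grids starts every active agent at $0$. While some active agent $i$ holds fewer than $d_i(a_i)$ columns, the first such agent takes a step. The auction ends because the quota at $r_i$ is zero. Let $y_i$ be the number of columns $i$ holds at the end. Then

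$$y_i\ge d_i(a_i),\qquad\text{and}\qquad y_i\le d_i(b_i-1)\ \text{ if }b_i>0. \tag{2}$$

The first inequality is the stopping rule. For the second, her last step began below her quota $d_i(b_i-1)$ and gained her at most one column, and other agents' steps gain her nothing. If $b_i=0$, then $y_i\le k$. So in every case $y_i\le2k$.

The *target* $x$ is the position vector produced by the auction when every integer in $[0,r_i]$ is a grid point. We never compute it. It satisfies (2) with $a_i=b_i=x_i$ and $y_i=w_i(x)$.

**Lemma 3.2.** *For an auction on any grids, let $I=\{i\in A:a_i<x_i<b_i\}$. Then $\|y-w(x)\|\le4k|I|$.*

*Proof.* Call $i\in A$ *behind* if $a_i<x_i$, and *ahead* if $x_i<b_i$. By (2), an agent who is behind satisfies

$$w_i(x)\le d_i(x_i-1)\le d_i(a_i)\le y_i,$$

and an agent who is ahead satisfies

$$y_i\le d_i(b_i-1)\le d_i(x_i)\le w_i(x).$$

The agents in $I$ are both, so they have $y_i=w_i(x)$. An agent who is neither has $a_i=b_i=x_i$.

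Let $S$ consist of the agents who are behind but not ahead, together with those who are neither and have $y_i>w_i(x)$. Agents in $S$ have $x_i\ge b_i$, so they bid at least as strongly at the target as in the auction. Agents outside $S\cup I$ bid at most as strongly. Lemma 2.1 gives

$$\sum_{i\in S}\bigl(y_i-w_i(x)\bigr)\le w_I(x)\le2k|I|.$$

Every term on the left is non-negative, and $S$ contains every active agent with $y_i>w_i(x)$. Hence $\sum_{i\in A}(y_i-w_i(x))_+\le2k|I|$. Exchanging the two profiles, and exchanging ahead with behind, gives $\sum_{i\in A}(w_i(x)-y_i)_+\le\sum_{i\in I}y_i\le2k|I|$. ∎

An auction can therefore be inaccurate only if many agents straddle their targets. Bisecting the straddled cells then makes progress.

> **Protocol 1: Refining the Grids**
> 1. Give each active agent the grid $\{0,l_i,c_i,r_i\}$.
> 2. Repeat $T=8k^2L$ times: run the auction, and add $\lfloor(a_i+b_i)/2\rfloor$ to the grid of every straddling agent.
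> 3. Return the outcomes, with holdings $y^1,\dots,y^T$, and the average $\bar y$ of these holdings.

**Lemma 3.3.** *We have $\frac1T\sum_{\tau=1}^T\|y^\tau-w(x)\|\le\frac{|A|}{2k}$.*

*Proof.* The target does not depend on the grids. Whenever $i$ belongs to the set $I$ of Lemma 3.2, the cell with $x_i$ in its interior is bisected. This cell initially has length at most $2^L$, and a cell of length one has no integer in its interior. So each agent belongs to $I$ at most $L$ times. By Lemma 3.2, the average is at most $4kL|A|/T$. ∎

### 3.2 Shrinking the Windows

> **Protocol 2: Local Balancing**
> 1. Give each active agent the window $[0,2^L]$.
> 2. For stages $j=1,\dots,L$, run Protocol 1. If $j<L$, replace the window of $i$ by $[l_i,c_i]$ when $\bar y_i\ge k-\frac12$, and by $[c_i,r_i]$ otherwise.
> 3. Among the outcomes of stage $L$, choose one that minimizes $\|y-k\|$. Return its straddling agents to position $0$, and output the resulting positions.

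Let $x^j$ be the target of stage $j$. Targets can move far between stages. The next lemma shows that their holdings remain close to $k$.

**Lemma 3.4.** *For $1\le j\le L$, we have $\|w(x^j)-k\|\le2j^2|A|$.*

*Proof.* Define the excess and the deficit of stage $j$ by

$$E_j=\sum_{i\in A}(w_i(x^j)-k)_+,\qquad D_j=\sum_{i\in A}(k-w_i(x^j))_+.$$

In stage 1 no quota exceeds $k$, so $E_1=0$. An agent who stops before position $2^L$ holds at least $k-1$ columns. An agent who reaches it holds at least $K\ge k$ dummies, by (1). So $D_1\le|A|$.

Now fix $j<L$. Write $x,w$ for the target of stage $j$ and its holdings, and use primes for stage $j+1$. Let $F$ be the set of agents whose target $x_i$ lies in the old window but not in the new one.

If $c_i<x_i\le r_i$, then $w_i\le k-1$. If $l_i\le x_i<c_i$, then $w_i\ge k$. Hence every $i\in F$ has $|\bar y_i-w_i|\ge\frac12$, and Lemma 3.3 gives

$$k|F|\le|A|. \tag{3}$$

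An agent $i\notin F$ has $x_i$ either in the new window or to the left of the old one. Therefore

$$\text{for }i\notin F:\qquad x_i\le r_i',\quad\text{and}\quad x_i<l_i'\ \text{ implies }\ w_i=2k. \tag{4}$$

*Excess.* Let $S$ consist of the active agents with $x_i'<x_i$, and those with $x_i'=x_i$ and $w_i'>k$. Lemma 2.1 with $I=\emptyset$ gives $w_S'\le w_S$.

For $i\in S\setminus F$, either $w_i'>k$ or $x_i'<r_i'$. In both cases $w_i'\ge k-1$. So

$$\sum_{i\in S}(w_i'-k)_+\le\sum_{i\in S}(w_i-k)+|S|+k|S\cap F|.$$

Next suppose $i\in A\setminus(S\cup F)$ and $w_i'>k$. Then $x_i'>x_i$, and (2) forces $x_i'\le l_i'$. By (4), $w_i=2k\ge w_i'$, so her excess has not grown. Finally, each agent in $F\setminus S$ has excess at most $k$. Adding up and using (3),

$$E_{j+1}\le E_j+|A|+k|F|\le E_j+2|A|.$$

*Deficit.* Now let $S$ consist of the active agents with $x_i'>x_i$, and those with $x_i'=x_i$ and $w_i'<k$. Lemma 2.1 gives $w_S'\ge w_S$, so

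$$\sum_{i\in S}(k-w_i')_+\le\sum_{i\in S}(k-w_i')+E_{j+1}\le D_j+E_{j+1}.$$

For $i\in A\setminus(S\cup F)$, either $w_i'\ge k$ or $x_i'<x_i\le r_i'$, so her deficit is at most $1$. Each agent in $F$ has deficit at most $k$. By (3),

$$D_{j+1}\le D_j+E_{j+1}+2|A|.$$

The two recurrences give $E_j\le2(j-1)|A|$ and $D_j\le(j^2+j-1)|A|$. Their sum is at most $2j^2|A|$. ∎

*Proof of Theorem 3.1.* By Lemmas 3.3 and 3.4, the outcome chosen in Step 3 of Protocol 2 has $\|y-k\|\le3L^2|A|$.

In stage $L$ the windows have length two, so the cells inside them have length one. A straddling agent is therefore to the left of her window, and by (2) she holds exactly $2k$ columns. If $Z$ is the set of straddling agents, then $k|Z|\le3L^2|A|$.

Returning $Z$ to position $0$ can change the holder only of the $2k|Z|$ columns that $Z$ held. Each such change alters the norm by at most two. Thus

$$\|w(u')-k\|\le3L^2|A|+4k|Z|\le15L^2|A|=\eta|A|.$$

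Learning the bids at $u$ costs $nm$ queries. In each of the $L$ stages, an active agent has at most $T+4$ grid points, and each costs at most $m$ queries. The auctions need no further queries. The total is $O(K^2L^2nm)$. ∎

## 4 From Local to Global Allocations

Theorem 3.1 has two limitations. Its guarantee holds only on average over $A$, and the active agents may take columns from everyone else. We overcome both by allowing each agent a small loss, and activating her only when she loses more.

### 4.1 Growing the Active Set

> **Protocol 3: Global Balancing**
>
> Start every agent at position $0$. For $\kappa=K,\,K-s,\,\dots,\,K-(L-1)s$, run the following *phase*.
> 1. Set $k=\kappa-s$, $A=\emptyset$, and $\Phi=\sum_i(\kappa-w_i)_+$.
> 2. While $\sum_i(k-w_i)_+>\Phi/2$:
>    - add to $A$ every agent who holds fewer than $k$ columns;
>    - apply Theorem 3.1 to $A$ and $k$;
>    - discard columns held by active agents until each holds at most $k$.

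The discards ensure that the hypothesis of Theorem 3.1 holds at every call.

**Theorem 4.1.** *Protocol 3 uses $O(L^{16}n^2)$ queries. At its end, every agent holds at least $K/2$ columns, and at most $3Kn$ columns are held or discarded.*

*Proof.* Fix a phase with $\Phi>0$, and consider the potential

$$\Psi=\sum_{i\in A}(k-w_i)+\sum_{i\notin A}(\kappa-w_i)_+.$$

Initially $\Psi=\Phi$, and $\Psi\ge0$ whenever agents have just been added. The three operations affect it as follows.

- Adding an agent to $A$ lowers $\Psi$ by $s$.
- A call to Theorem 3.1 does not raise $\Psi$. Bids only become stronger, so no held column becomes unclaimed and no inactive agent gains a column. The net gain of $A$ is therefore at least the total loss of the other agents.
- Discarding raises $\Psi$ by the number of columns discarded, which is at most $\eta|A|$.

We show by induction that $|A|\le2\Phi/s$ throughout the phase, and that there are fewer than $16L$ calls. Suppose that $\rho<16L$ calls have been made and a new batch of agents has just joined. Since $16L\eta=s/2$,

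$$0\le\Psi\le\Phi-s|A|+\rho\eta|A|\le\Phi-\frac{s|A|}{2}.$$

Hence $|A|\le2\Phi/s$.

Just before any of these batches joined, the agents already in $A$ had total deficit at most $\eta\cdot2\Phi/s\le\Phi/4$ below $k$. By the loop condition, the other agents had total deficit more than $\Phi/4$. No agent has deficit above $K$, so every batch has more than $\Phi/(4K)$ members. It follows that

$$(\rho+1)\frac{\Phi}{4K}<\frac{2\Phi}{s},\qquad\text{that is,}\qquad\rho+1<\frac{8K}{s}=16L.$$

This completes the induction. The phase discards at most $16L\cdot\eta\cdot2\Phi/s=\Phi$ columns.

The first phase has $\Phi=Kn$, and $\Phi$ at least halves from each phase to the next. So at most $2Kn$ columns are discarded in all. At the end, the total deficit below $K-Ls=K/2$ is at most $Kn/2^L<1$, and hence is zero.

After each discarding step every agent holds at most $K$ columns, because inactive agents only lose columns. So at most $Kn$ columns are held at the end.

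There are at most $16L^2$ calls, each costing $O(K^2L^2nm)$ queries. The total is $O(K^3L^4n^2)=O(L^{16}n^2)$. ∎

### 4.2 Dividing the Cake

Theorem 4.1 and Lemma 2.2 give a partial allocation with little envy. However, the winning prefixes could be very short, leaving almost all of the cake unallocated. We prevent this by choosing the columns with a procedure that resembles the protocol of [1].

Let $\mu=\sum_iV_i$. This is the valuation of our apex. No agent can answer queries for $\mu$, but we can imitate its cuts well enough.

**Lemma 4.2.** *Let $R$ be an ordered piece whose intervals have been evaluated by all agents, with $\mu(R)>0$. With $O(nB)$ queries we can split $R$ into $B$ consecutive parts, each of $\mu$-measure at least $\mu(R)/(2B)$.*

*Proof.* Each agent with $V_i(R)>0$ marks the prefixes worth $jV_i(R)/(2B)$, for $1\le j<2B$. Give each of her marks weight $V_i(R)/(2B)$. For a prefix $X$, let $\tilde\mu(X)$ be the total weight of the marks up to and including its end. Then

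$$0\le\mu(X)-\tilde\mu(X)\le\frac{\mu(R)}{2B}.$$

For $1\le b<B$, let $X_b$ be the shortest prefix with $\tilde\mu(X_b)\ge b\mu(R)/B$. Applying the upper bound to shorter prefixes and using the continuity of $\mu$,

$$\frac{b\,\mu(R)}{B}\le\mu(X_b)\le\frac{(b+\frac12)\mu(R)}{B}.$$

Cut $R$ at the ends of these prefixes. ∎

> **Protocol 4: One Layer on a Residue $R$**
> 1. Split $R$ into $3m$ parts by Lemma 4.2, and have every agent evaluate their intervals.
> 2. In the order $1,\dots,n$, each agent picks her $12K$ favorite remaining parts, called her *prizes*. Let $p_i$ be the value to $i$ of her worst prize. The $m$ parts left to the apex are called *cores*.
> 3. Form $m$ columns, each consisting of one core followed by two prizes of a single agent, called its *owner*. Each agent owns $6K$ columns. If $p_i>0$, give agent $i$ the extra level $2p_i$.
> 4. Run Protocol 3.
> 5. Each agent selects $K/2$ of the columns she holds. For each real column she receives its winning prefix. For each dummy she receives a whole unclaimed real column, a different one each time.

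Step 5 is possible because at least $m-3Kn=3Kn$ real columns are unclaimed.

**Lemma 4.3.** *In the partial allocation made by Protocol 4, no agent envies another by more than $K\sigma/2$. The allocated cake has $\mu$-measure at least $\mu(R)/144$.*

*Proof.* By Lemma 2.2, agent $i$ values every piece handed out at no more than $\lambda_i+\sigma$. She values each of her own pieces at no less than $\lambda_i$; for the replacements of dummies this holds because then $\lambda_i=0$. Everyone receives $K/2$ pieces, which gives the first claim.

Call agent $i$ *low* if $p_i>0$ and she has made all her bids at level $2p_i$. Each column she owns is worth at least $2p_i$ to her, so all $6K$ of them are held or discarded. By Theorem 4.1, there are at most $3Kn/(6K)=n/2$ low agents.

Every agent picks before the apex, so agent $i$ values each core at no more than $p_i$. Suppose $i$ is not low.

- If $p_i>0$, she has made no dummy bids, and all her bids have level at least $2p_i>p_i$. Each prefix she receives therefore contains the whole core of its column.
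- If $p_i=0$, all cores are worthless to her. Her real bids have positive value, so they extend past the core. The whole columns that replace her dummies also contain their cores.

Thus at least $(n/2)(K/2)$ cores are allocated. Each has $\mu$-measure at least $\mu(R)/(6m)=\mu(R)/(36Kn)$, for a total of at least $\mu(R)/144$. ∎

*Proof of Theorem 1.1.* Start with $R=[0,1]$. Run Protocol 4 up to $\Gamma$ times, each time on all the cake not yet allocated, including discarded columns. Stop early if $\mu(R)=0$. Give the final residue to agent 1.

By Lemma 4.3, the final residue has $\mu$-measure at most $ne^{-\Gamma/144}\le\varepsilon/2$. By additivity, the envy of any agent toward any other is at most

$$\Gamma\cdot\frac{K\sigma}{2}+\frac{\varepsilon}{2}=\varepsilon.$$

Each layer adds $O(m)$ cut points to the partition, so the residue always has $O(\Gamma m)$ intervals. Evaluating these intervals and applying Lemma 4.2 costs $O(\Gamma^2nm)$ queries over all layers. The main cost is the $\Gamma$ runs of Protocol 3, which use $O(\Gamma L^{16}n^2)=O(n^2\log^{17}(n/\varepsilon))$ queries. ∎

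## 5 A Matching Lower Bound

The following argument is essentially that of Procaccia [18], with the error $\varepsilon$ carried along.

**Lemma 5.1.** *Let $n\ge4$ and $\varepsilon\le1/8$. Every protocol that always returns an $\varepsilon$-envy-free allocation asks at least $\frac1{12}\,n\cdot\min\{n,1/\varepsilon\}$ queries when all valuations are uniform.*

*Proof.* On uniform valuations some share has length at most $1/n$, so every share has length at most $1/n+\varepsilon$.

Suppose agent $i$ is asked $q$ queries. Their endpoints and cut points divide the cake into at most $2q+1$ intervals. The longest of these, $C$, has length at least $1/(2q+1)$.

Suppose $|C|>1/n+2\varepsilon$. Then $C$ meets some share $A_j$ with $j\ne i$ in positive length. Change $V_i$ by moving almost all of its mass in $C$ into $C\cap A_j$, keeping the density positive. None of her answers changes, so the protocol returns the same allocation. But she now values $A_j$ above $1/n+2\varepsilon$ and $A_i$ at no more than $1/n+\varepsilon$, a contradiction.

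Hence $1/(2q+1)\le1/n+2\varepsilon\le1/2$. This gives

$$q\ge\frac1{4(1/n+2\varepsilon)}\ge\frac{\min\{n,1/\varepsilon\}}{12}.$$

Summing over the agents proves the lemma. ∎

The proof applies to each execution, so it also covers randomized protocols that never err.

*Proof of Theorem 1.2.* Lemma 5.1 gives the lower bound, and Theorem 1.1 gives the upper bound for $\varepsilon\le1/n$.

For larger $\varepsilon$ we use the known $O(n/\varepsilon)$ method [8]. Each agent cuts the cake into $\lceil4/\varepsilon\rceil$ intervals of equal value, and we replace her valuation by one that is uniform on each of them. This changes the value of any interval by at most $\varepsilon/2$. Every profile of non-atomic additive valuations has an envy-free allocation into $n$ intervals [22]. Such an allocation for the replacement valuations is $\varepsilon$-envy-free for the true ones. ∎

## 6 Conclusion and Future Work

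Checking all pairwise comparisons is, up to polylogarithmic factors, the whole query cost of envy-free division at any inverse-polynomial accuracy. Acyclic comparisons, similar to those of [1], provide good columns, and a polylogarithmic number of local repairs handle the cycles.

Three questions remain. First, our protocol gives no bound for $\varepsilon=0$, and we do not know whether exact envy-freeness can be reached with nearly quadratically many queries, even with randomization. Second, the exponent $17$ can probably be reduced, and it would be interesting to know the true dependence on $\log(1/\varepsilon)$. Third, our auction lets every agent bid on every column. When envy matters only along the edges of a network, can the number of queries be made nearly linear in the number of edges?
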